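# Infinite percolation clusters in the plane are not quasi-isometric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large-scale geometry of supercritical bond percolation on $\mathbb Z^2$. Answering the planar case of a question of Abért and Benjamini, we show that for every $1/2<p<1$, two independent infinite clusters, with their graph metrics, are almost surely not quasi-isometric.

## 1. Introduction

In 2003 Abért asked whether the infinite clusters of two independent bond percolations on a Cayley graph are almost surely quasi-isometric. Benjamini independently raised the case of $\mathbb Z^d$; see Peled [12] for the history.

**Definition 1.1.** A map $\phi\colon X\to Y$ between metric spaces is a *$K$-embedding* if
$$d(x,x')/K-K\le d(\phi x,\phi x')\le K\,d(x,x')+K\qquad\text{for all }x,x'\in X.$$
It is a *$K$-quasi-isometry* if, in addition, every point of $Y$ is within distance $K$ of $\phi(X)$. The spaces are *quasi-isometric* if such a map exists for some $K\ge 1$.

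Since the question seemed difficult, Szegedy suggested ignoring connectivity and giving a random set the metric of the ambient space. He conjectured the following statement, which was studied by Peled [12] and proved by Basu and Sly [5].

**Theorem 1.2.** *Two independent Poisson processes on the line are almost surely quasi-isometric.*

Basu, Sidoravicius and Sly [4] took the method into the plane, where they constructed Lipschitz embeddings of one random field into another. In the opposite direction, Li, Yu and Zheng [11] showed that independent Bernoulli subsets of a product of two regular trees are not quasi-isometric, using the rigidity of that space.

These results concern ambient metrics. As far as we know, the original question has not been answered for $\mathbb Z^d$ for any $d\ge2$ and any supercritical $p<1$. We answer it in the plane, for all $p$.

**Theorem 1.3.** *Let $1/2<p<1$, and let $X$ and $Y$ be the infinite clusters of two independent bond percolations on $\mathbb Z^2$ with parameter $p$, each with its graph metric. Then almost surely $X$ and $Y$ are not quasi-isometric.*

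If $X$ were quasi-isometric to a fixed graph with positive probability, then $X$ and $Y$ would be quasi-isometric with positive probability. This gives the following corollary.

**Corollary 1.4.** *For every connected, locally finite graph $H$, almost surely $X$ is not quasi-isometric to $H$. In particular, Theorem 1.3 remains true when the two parameters differ.*

Our proof uses planarity in an essential way, and we do not settle the case $d\ge3$.

The construction uses a tool from the work of Balister, Bollobás, Morris and Smith [3] on subcritical cellular automata. They enclose a bad region in a polytope with perturbed faces, and obtain each face by 'pinching' a hyperplane around bad cubes, from the largest scale down. We also enclose a bad region in perturbed polygons, but we leave small gates in them. Pinching supplies the open paths that join the gates. These paths have linear length, as in Antal and Pisztora [2], and they also stay in a narrow cone, of arbitrary direction, at every scale. The new ingredient is a count of the positions of the gates.

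## 2. An outline of the proof

For each $K$ we shall find a family of finite configurations such that seeing *some* member is much more likely than seeing a $K$-quasi-isometric image of any *given* member. The difficulty is that a rare configuration usually has a far cheaper image, obtained by shrinking it.

To prevent shrinking we start from a *core*, a finite graph with about $n$ nested cycles, all of whose images have diameter at least $n/3$. The pigeonhole principle provides a class of cores that become only slightly cheaper when replaced by their images.

We surround the core by about $\beta n$ *barriers*. Each consists of closed dual paths, called *slits*, separated by open *gates*. The image of a barrier must again surround a core, so to leading order it costs as much as the original. A slit of length $g$ has an image whose ends are at distance $O(g)$, and this leaves in effect $O(g)$ positions for the next gate. In building the barrier, however, we may use any $g$ between $s^{3/4}$ and $s$. We therefore gain a factor of order $\sum 1/g\asymp\log s$ at each gate. For large $s$ this beats every constant depending on $K$.

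Let us fix $p\in(1/2,1)$ and an integer $K\ge1$. Positive constants $c,C$ depend only on $p$, while $c_K,C_K$ may also depend on $K$; their values may change from line to line. We write $|\cdot|$ for the Euclidean norm. We use the Harris and BK inequalities and planar duality as in [10].

A dual edge is *closed* if the edge it crosses is closed. Closed dual edges form a subcritical percolation, so the Ornstein–Zernike theorem of Campanino and Ioffe [6] applies (see also [7]).

**Theorem 2.1.** *There is a norm $\tau$ on $\mathbb R^2$, which is the support function of a convex body with analytic boundary of strictly positive curvature, such that the following holds. The probability that dual vertices $x$ and $y$ are joined by a closed dual path lies between $c\,G(x-y)$ and $C\,G(x-y)$, where*
$$G(x):=(1+|x|)^{-1/2}e^{-\tau(x)}.$$

For $e\ne0$ put $t_e:=\nabla\tau(e)$, so that $\langle t_e,e\rangle=\tau(e)$. If $\theta\in[0,\pi]$ is the angle between $x$ and $e$, then the curvature condition gives
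$$c|x|\theta^2\le\tau(x)-\langle t_e,x\rangle\le C|x|\theta^2. \tag{1}$$
Each annulus $k\le|x|<k+1$ with $k\ge1$ therefore contributes at most $Ck^{-1/2}\sum_{l\ge0}e^{-cl^2/k}\le C$ to the following sum, and so
$$\sum_{x\in\mathbb Z^2,\ |x|\le g}G(x)e^{\langle t_e,x\rangle}\le Cg\qquad\text{for all }g\ge1. \tag{2}$$

For a bounded set $A$, let $W(A)$ be the $\tau$-perimeter of its convex hull. We use three standard facts. The function $W$ is increasing; passing to the $\rho$-neighbourhood increases it by at most $C\rho$; and a polygonal loop has $\tau$-length at least $W$ of its vertex set.

## 3. The main proposition

In this section we state the main proposition and deduce Theorem 1.3 from it.

**Proposition 3.1.** *There exists $\eta>0$ such that the following holds for all large even $n$. There are a rectangle $\mathcal D=[-n^2,\rho]\times[-n^2,n^2]$ with $0<\rho\le n^2$, finitely many events $E_\omega$ determined by the edges in $\mathcal D$, and corresponding events $F_\omega$, with these properties.*

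*(a) On $E_\omega$, the segment from $0$ to $(\rho,0)$ is open.*

*(b) Suppose that the configuration of $X$ satisfies $E_\omega$ and contains an infinite open path from $(\rho,0)$ whose other vertices are strictly to the right of $\mathcal D$. If $\phi\colon X\to Y$ is a $K$-quasi-isometry, then the configuration of $Y$, translated by $-\phi(0)$, satisfies $F_\omega$.*

*(c) We have $\mathbb P(\bigcup_\omega E_\omega)>0$ and $\max_\omega\mathbb P(F_\omega)\le e^{-\eta n^2}\,\mathbb P(\bigcup_\omega E_\omega)$.*

Let $\Diamond(x,y)$ be the closed rhombus with long diagonal $[x,y]$ whose sides have slopes $\pm1/100$ relative to that diagonal. The following lemma is proved in Section 4.

**Lemma 3.2.** *There is an integer $R_0$ such that, for all distinct $x,y\in\mathbb Z^2$, with probability at least $c$ there is an open path from $x$ to $y$ of length at most $C|x-y|$ that stays within distance $R_0$ of $\Diamond(x,y)$.*

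We call such a path *pinched*. Its existence is an increasing event.

*Proof of Theorem 1.3.* Let $E=\bigcup E_\omega$ and $N=\lceil1/\mathbb P(E)\rceil$. Choose $N$ disjoint translates $x_i+\mathcal D$ inside $\{(a,h):a\le-|h|-4R_0\}$ and within distance $L=Cn^2\sqrt N$ of the origin.

Let $H_i$ be the event that there is an open path of length at most $CL$ from $x_i+(\rho,0)$ to the origin, and an infinite open path from the origin, with all their vertices other than $x_i+(\rho,0)$ strictly to the right of $x_i+\mathcal D$. Apply Lemma 3.2 to $x_i+(\rho+2R_0,0)$ and $0$, and to $0$ and $(k,0)$ with $k\to\infty$. Together with Harris's inequality this gives $\mathbb P(H_i)\ge c$.

Let $V$ count the indices $i$ for which both $H_i$ and the translate of $E$ by $x_i$ occur in the configuration of $X$. These two events are independent, so $\mathbb EV\ge c$. Also $V$ is at most a binomial variable of mean at most $2$, so $\mathbb EV^2\le6$. Hence $\mathbb P(V>0)\ge c$.

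Condition on a configuration with $V>0$, and fix an index $i$ counted by $V$ and a corresponding $\omega$. By (a) we have $d_X(0,x_i)\le CL$. If there is a $K$-quasi-isometry with $|\phi(0)|\le n$, then by (b) the translate of $F_\omega$ by some point within distance $C_KL$ of the origin occurs for $Y$. By independence and (c), this has probability at most
$$C_KL^2\max_\omega\mathbb P(F_\omega)\le C_Kn^4e^{-\eta n^2}.$$
Letting $n\to\infty$, we find that with probability at least $c$ there is no $K$-quasi-isometry from $X$ to $Y$. This event is measurable, by local finiteness and compactness, and it is translation invariant. It therefore has probability $1$. Since $K$ was arbitrary, the theorem follows. ∎

## 4. Pinched paths and slits

We first prove Lemma 3.2. The argument is a planar form of the pinching in [3, Sections 4 and 5], with bad sets defined by the usual removal of isolated islands (compare [8]).

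*Proof of Lemma 3.2.* Let $\Delta_0$ be a large constant and put $\Delta_{k+1}=\Delta_k^{3/2}$. Call $v\in\mathbb Z^2$ *good* if $\ell v+[-2\ell,2\ell]^2$ contains an open circuit with $\ell v+[-\ell,\ell]^2$ strictly inside it. By duality and Theorem 2.1, we may fix $\ell$ so that a site is bad with probability at most $\Delta_0^{-6}$. Circuits belonging to good sites at $\ell_\infty$-distance $1$ intersect, since they surround a common point and neither can contain the other.

Let $\mathcal B_0$ be the set of bad sites, and put
$$\mathcal B_{k+1}:=\{z\in\mathcal B_k:\ \Delta_k<|z-z'|\le\Delta_{k+1}/10\text{ for some }z'\in\mathcal B_k\}.$$
The event $z\in\mathcal B_k$ depends only on edges within distance $\ell\Delta_k/5$ of $\ell z$. Hence $\mathbb P(z\in\mathcal B_k)\le\Delta_k^{-6}$ by induction, because $\Delta_{k+1}^2\Delta_k^{-12}=\Delta_{k+1}^{-6}$.

Choose $v,v'$ with $\ell v,\ell v'$ nearest to $x,y$. With probability at least $1/2$, for every $k$ the set $\mathcal B_k$ has no point within distance $\Delta_{k+1}$ of $v$ or $v'$. Assume this, and take orthonormal coordinates in which $v=(0,0)$ and $v'=(g,0)$.

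**Claim 4.1.** *For each $k\ge0$ there is a function $f_k$ on $[0,g]$, vanishing at both ends and with Lipschitz constant at most $500\sum_{l\ge k}\Delta_l^{-1/2}\le1/200$, whose graph is at distance more than $\Delta_k$ from $\mathcal B_k$.*

*Proof of Claim 4.1.* For large $k$ take $f_k=0$. Given $f_{k+1}$, consider the points of $\mathcal B_k$ within distance $\Delta_k$ of its graph. Let $\mathcal Z$ be a maximal set of such points at mutual distances more than $\Delta_k$. No $z\in\mathcal Z$ is in $\mathcal B_{k+1}$, so any point of $\mathcal B_k$ within distance $\Delta_{k+1}/10$ of $z$ is within distance $\Delta_k$ of $z$. In particular, the abscissae $a_z$ of the points of $\mathcal Z$ differ by at least $\Delta_{k+1}/20$. By our assumption they are also this far from $0$ and $g$. Set
$$f_k(a):=f_{k+1}(a)+10\Delta_k\sum_{z\in\mathcal Z}\big(1-50|a-a_z|/\Delta_{k+1}\big)_+.$$
The bumps have disjoint supports and slope $500\Delta_k^{-1/2}$.

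Suppose that a point $w$ of the new graph is within distance $\Delta_k$ of some $z'\in\mathcal B_k$. If $w$ lies on the bump of $z$, then $|z'-z|\le\Delta_{k+1}/10$, and so $|z'-z|\le\Delta_k$. If $w$ lies on no bump, then $|z'-z|\le\Delta_k$ for some $z\in\mathcal Z$, by maximality. In both cases $|w-z|\le2\Delta_k$. But then the bump of $z$ has raised $w$ by at least $9\Delta_k$, whereas $z$ is within distance $\Delta_k$ of the old graph. This is a contradiction. ∎

The sites whose unit squares meet the graph of $f_0$ are good, and there are at most $C(g+1)$ of them. Their circuits form a connected set of at most $C|x-y|$ edges within bounded distance of $\Diamond(x,y)$. Finally, require all edges in $\ell v+[-2\ell,2\ell]^2$ and $\ell v'+[-2\ell,2\ell]^2$ to be open, and apply Harris's inequality. ∎

We next confine closed dual paths. Write $Q(z)=z+[-R,R]^2$, where $R$ is a large integer chosen in the next proof. Let $\Omega(z,z')$ be the set of points of $\Diamond(z,z')$ within distance $|z-z'|^{2/3}$ of $[z,z']$. A *slit* from $z$ to $z'$ is a closed dual path in $\Omega(z,z')$ that joins a face bordering $Q(z)$ to a face bordering $Q(z')$ and crosses no edge of either square.

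**Lemma 4.2.** *If $z,z'\in\mathbb Z^2$ are sufficiently far apart, then a slit from $z$ to $z'$ exists with probability at least $c\,G(z'-z)$.*

*Proof.* Let $g=|z'-z|$. Let $y,y'$ be dual vertices nearest to the points of $[z,z']$ at distance $R/2$ from $z,z'$. A closed dual path from $y$ to $y'$ inside $\Omega=\Omega(z,z')$ contains a slit.

By the BK inequality, the probability that some such path leaves $\Omega$ is at most $C\sum_{x\notin\Omega}G(x-y)G(y'-x)$. Let $\theta,\theta'$ be the angles that $x-y$ and $y'-x$ make with $y'-y$. One of these two vectors has length at least $|y'-y|/2$, so by (1) each term is at most
$$C\,G(y'-y)\exp\big(-c|x-y|\theta^2-c|y'-x|\theta'^2\big).$$
If $x\notin\Diamond(z,z')$, then either $|x-y|\ge cR$ and $\theta\ge c$, or $|y'-x|\ge cR$ and $\theta'\ge c$. If $x\in\Diamond(z,z')\setminus\Omega$, then $|x-y|\theta^2\ge cg^{1/3}$. The sum is therefore at most
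$$C\,G(y'-y)\big(e^{-cR}+g^2e^{-cg^{1/3}}\big),$$
with constants independent of $R$. For large $R$, and then large $g$, this is less than half the probability that $y$ and $y'$ are joined. ∎

## 5. Cores

We begin with two deterministic lemmas. Let $\psi$ be a $\Lambda$-embedding of one connected graph in another. For each edge of the first graph, fix a geodesic between the images of its ends. For a subgraph $S$, let $\widehat S$ be the union of $\psi(S)$ and the geodesics of the edges of $S$. Then $\widehat S$ lies within distance $2\Lambda$ of $\psi(S)$, and it is connected if $S$ is. Moreover, $\widehat S$ and $\widehat T$ are disjoint if $d(S,T)\ge6\Lambda^2$.

**Lemma 5.1.** *Let $\phi\colon X\to Y$ be a $K$-quasi-isometry, and suppose that every path in $X$ from $S$ to $T$ meets $U$. Then every path in $Y$ that starts within distance $2K$ of $\phi(S)$ and ends within distance $2K$ of $\phi(T)$ passes within distance $9K^3$ of $\phi(U)$.*

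*Proof.* Follow the path by a sequence of vertices of $X$, starting in $S$ and ending in $T$, whose images are within distance $2K$ of its successive vertices. Consecutive terms are at distance at most $6K^2$. Joining them by geodesics, we see that some term is within distance $6K^2$ of $U$. Now apply $\phi$. ∎

The next notion is an instance of a fat minor in the sense of [9]. Connected subgraphs $O_1,\dots,O_8,L_1,L_3,L_5,L_7,S,T$ form an *$f$-shield* if the pairs
$$O_kO_{k+1}\ (k\bmod 8),\qquad L_kO_k\ (k\text{ odd}),\qquad SL_1,\quad SL_5,\quad TL_3,\quad TL_7$$
intersect, and all other pairs are at distance at least $f$. Write $O=\bigcup O_k$.

**Lemma 5.2.** *If a graph containing a $6\Lambda^2$-shield is $\Lambda$-embedded in a subgraph of $\mathbb Z^2$, then every path in $\mathbb Z^2$ from $\widehat S$ to $\widehat T$ meets $\widehat O$.*

*Proof.* Enlarge $\widehat S$ along $\widehat L_1$ and $\widehat L_5$, stopping just before $\widehat O_1$ and $\widehat O_5$. Enlarge $\widehat T$ similarly. We obtain disjoint connected sets $S',T'$ that avoid $\widehat O$. For even $k$, the set $\widehat O_k$ contains a path from $\widehat O_{k-1}$ to $\widehat O_{k+1}$. A path from $\widehat S$ to $\widehat T$ avoiding $\widehat O$ would now complete a $K_{3,3}$ minor in $\mathbb Z^2$, with sides $\{S',\widehat O_3,\widehat O_7\}$ and $\{T',\widehat O_1,\widehat O_5\}$. ∎

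Let $n$ be even, and let $N_k$ be the boundary cycle of $[-k,k]^2$. The graph $M_n$ consists of $N_n,\dots,N_{2n}$ and two edges between each $N_k$ and $N_{k+1}$. These edges lie on the horizontal axis if $k$ is even, and on the vertical axis if $k$ is odd.

**Lemma 5.3.** *If $n\ge18\Lambda^2$ and $M_n$ has a $\Lambda$-embedding in a connected subgraph $A$ of $\mathbb Z^2$, then $A$ has Euclidean diameter at least $n/3$.*

*Proof.* Let $k$ be even with $n<k<2n$. Cut $N_k$ into eight arcs of length $k$, centred at the corners and at the midpoints of the sides. Let $S$ be the part of $M_n$ from $N_n$ to $N_{k-2}$, and $T$ the part from $N_{k+2}$ to $N_{2n}$. Join $N_k$ to $S$ along two opposite quarters of $N_{k-1}$, and to $T$ along two opposite quarters of $N_{k+1}$. This gives an $(n/3)$-shield in $M_n$.

By Lemma 5.2, every lattice path from $\widehat N_n$ to $\widehat N_{2n}$ meets $\widehat N_k$ for each even $k$. These sets are disjoint, so the path has at least $n/2$ edges. ∎

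A *core* is a finite connected subgraph $A$ of $\mathbb Z^2$ whose lexicographically largest vertex is the origin. Let $\mu(A)$ be the probability that the cluster of the origin is exactly $A$. Let $\mathcal C_j$ be the set of cores in which $M_n$ has a $(2K)^j$-embedding.

The remaining parameters are chosen in the following order. First put
$$r=9K^3+3KR,\qquad D=100K(r+R_0).$$
Then choose a large integer $s$, a small $\beta\in(0,1)$, and a large integer $J$. Finally let $n\to\infty$, and put $b=\lfloor\beta n\rfloor$. The constants $c_K,C_K$ never depend on $s,\beta,J$, but those implicit in $O(\cdot)$ and $o(\cdot)$ may. Define
$$Z_j:=\sum_{A\in\mathcal C_j}\mu(A)e^{-bW(A)}.$$
A translate of $M_n$ belongs to $\mathcal C_0$, so $e^{-C_0n^2}\le Z_0\le\dots\le Z_J\le1$, where $C_0$ depends only on $p$. We may therefore fix $j<J$ with
$$Z_{j+1}\le e^{C_0n^2/J}Z_j. \tag{3}$$
Let $\mathcal C$ be the finite set of $A\in\mathcal C_j$ with $W(A)\le2C_0n^2/b$. The other cores contribute at most $e^{-2C_0n^2}$ to $Z_j$, so
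$$\sum_{A\in\mathcal C}\mu(A)e^{-bW(A)}\ge Z_j/2. \tag{4}$$
Each $A\in\mathcal C$ has $W(A)=O(n)$, and has diameter at least $n/3$ by Lemma 5.3.

## 6. Construction of barriers

Fix $A\in\mathcal C$. Let $\delta(x)$ be the distance from $x$ to the convex hull of $A$, and let $\nu=\nabla\delta$. Put $\rho_i=s^5+10si$ and $\rho=\rho_{b+2}$. We build one barrier along each of the convex curves $\{\delta=\rho_i\}$, for $0\le i\le b+1$. These curves have curvature at most $s^{-5}$.

The *right ray* is the segment from $0$ to $(\rho,0)$. The *left ray* is the horizontal segment, level with a fixed leftmost vertex of $A$ and to its left, on which $\rho_0-D\le\delta\le\rho$. Both rays cross each curve perpendicularly at a lattice point.

Divide each curve into arcs of length between $s^2$ and $2s^2$, using these two points among the division points. Round the division points to nearest lattice points, which we call *corners*. For consecutive corners $v,v'$, take orthonormal coordinates $(a,h)$ with origin $v$ and first axis through $v'$. A sequence of lattice points from $v$ to $v'$ is *admissible* if every term has $|h|\le\sqrt s$, and every increment satisfies
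$$s^{3/4}\le\Delta a\le2s,\qquad|\Delta h|\le\sqrt{\Delta a}.$$

A *pattern* $\omega$ consists of a core $A\in\mathcal C$ and an admissible sequence for every pair of consecutive corners. Thus barrier $i$ receives a cyclic sequence of points $z_1,\dots,z_m$, where we suppress the index $i$. Put $g_k=|z_{k+1}-z_k|$, and call $Q(z_k)$ a *gate*. Let $m(\omega)$ be the total number of gates.

Let $z_k^\pm$ be a lattice point nearest to $z_k\pm D\nu(z_k)$. The *spoke* $\sigma_k$ is a fixed lattice path from $z_k^-$ through $z_k$ to $z_k^+$, of length at most $4D$, that stays within distance $2$ of the normal line at $z_k$. Let $a_k^\pm$ be a lattice point nearest to
$$\tfrac12(z_k^\pm+z_{k+1}^\pm)\pm\tfrac12g_k\,\nu(z_k).$$

**Definition 6.1.** The event $E_\omega$ is that all of the following hold.

1. The edges of $A$ and of both rays are open. All other edges meeting $A$, and the vertical edges at $(1,0),\dots,(D,0)$, are closed.
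2. All edges of all gates and spokes are open.
3. In each barrier, for each $k$ and each sign, there are pinched paths from $z_k^\pm$ to $a_k^\pm$ and from $a_k^\pm$ to $z_{k+1}^\pm$.
4. In each barrier, for each $k$, there is a slit from $z_k$ to $z_{k+1}$.

Write $P_k^\pm$ for the union of the two paths in item 3. The sets $\mathcal R_i^\pm=\bigcup_kP_k^\pm$ are the outer and inner *rings* of barrier $i$.

For large $s$, each step $z_{k+1}-z_k$ is almost perpendicular to $\nu(z_k)$. Each slit therefore runs along the diagonal of an approximate square, whose sides are $P_k^+$ and $P_k^-$. The following properties are immediate from this description.

- **(G1)** The slits and gates of barrier $i$ lie in the strip $|\delta-\rho_i|\le4s^{2/3}$, and its rings lie in $|\delta-\rho_i|\le2s$. The points $a_k^\pm$ lie outside the former strip.
- **(G2)** The rings are at distance at least $D/2$ from the regions $\Omega(z_k,z_{k+1})$, on opposite sides of them. The slit events depend on disjoint sets of edges, and items 1–3 involve none of these edges.
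- **(G3)** The sets $\sigma_k\cup P_k^+\cup\sigma_{k+1}$ for distinct, non-consecutive $k$ are at distance at least $s^{3/4}/2$.
- **(G4)** Joining the slits through the gates gives a dual loop with $\mathcal R_i^-$ inside and $\mathcal R_i^+$ outside. An open path can cross this loop only in a gate.

For large $n$, the event $E_\omega$ is determined by the edges in $\mathcal D$, and Proposition 3.1(a) holds. The next lemma, proved in Section 7, bounds the probability of an image.

**Lemma 6.2.** *There is a constant $\lambda\ge1$, depending only on $p$ and $K$, such that the following holds if $s$ is large. For every pattern $\omega$ there is an event $F_\omega$ satisfying Proposition 3.1(b) with*
$$\mathbb P(F_\omega)\le e^{o(n^2)}Z_{j+1}\,\Pi(\omega),\qquad\text{where }\ \Pi(\omega):=\prod\lambda g_k.$$
*The product is over all slits of all barriers, and the error term is uniform in $\omega$.*

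For the lower bound, we first check that the events $E_\omega$ do not overlap too much.

**Lemma 6.3.** *A configuration in $E_\omega$ lies in $E_{\omega'}$ for at most $(7D)^{2m(\omega)}$ patterns $\omega'$.*

*Proof.* The configuration determines the core, by item 1. Suppose that it lies in both $E_\omega$ and $E_{\omega'}$, and let $z_k$ be a gate centre of $\omega$ in barrier $i$.

Extend $\sigma_k$ at both ends along $P_{k-1}^\pm$ until it leaves the narrow strip in (G1). Do the same along $P_k^\pm$. This gives two open crossings of the strip, both within distance $Cs^{2/3}$ of $z_k$. By (G4), each meets a gate of $\omega'$. The gate centres of $\omega'$ are at least $s^{3/4}/2$ apart, so it is the same gate for both crossings. Beyond the spoke the two crossings diverge at almost a right angle, so the centre of this gate is within distance $3D$ of $z_k$.

By symmetry, the gate centres of the two patterns are in bijection, with corresponding centres at distance at most $3D$. ∎

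The following lemma contains the gain described in Section 2.

**Lemma 6.4.** *If $s$ is large enough, and then $\beta$ is small enough, we have*
$$\sum_\omega\frac{\mathbb P(E_\omega)}{(7D)^{2m(\omega)}\Pi(\omega)}\ge Z_j\exp\Big(\frac{bn}{4s}-O(n)\Big).$$

*Proof.* The rays have length $O(n)$. By (G2), Harris's inequality and Lemmas 3.2 and 4.2,
$$\mathbb P(E_\omega)\ge e^{-O(n)}\mu(A)\prod c_K\,G(z_{k+1}-z_k).$$
For a fixed core, the resulting lower bound on the sum factorizes over pairs $v,v'$ of consecutive corners.

Fix such a pair, and let $t=t_{v'-v}$. By (1), every admissible increment $x$ satisfies $\tau(x)\le\langle t,x\rangle+C$. The linear terms add up to $\tau(v'-v)$, so the factor belonging to $v,v'$ is at least
$$e^{-\tau(v'-v)}\sum_{\text{admissible}}\ \prod_k\kappa\,g_k^{-3/2},$$
where $\kappa>0$ depends only on $p$ and $K$.

We generate admissible sequences as follows. While the remaining distance along the first axis exceeds $2s$, take any step with $s^{3/4}\le\Delta a\le s$ and $|\Delta h|\le\sqrt{\Delta a}$, where $\Delta h$ has sign opposite to that of $h$ (and is non-negative if $h=0$). This keeps $|h|\le\sqrt s$. The total weight of the available steps is at least
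$$\frac\kappa2\int_{s^{3/4}}^sa^{-3/2}\sqrt a\,da=\frac\kappa8\log s\ge4,$$
if $s$ is large. After at least $|v'-v|/s-2$ steps, the remaining distance lies in $(s,2s]$. One more admissible step then reaches $v'$. Hence the factor is at least
$$e^{-\tau(v'-v)}\cdot4^{|v'-v|/s-2}\cdot\kappa(3s)^{-3/2}\ \ge\ \exp\big(-\tau(u'-u)+|u'-u|/s\big),$$
where $u,u'$ are the division points before rounding. Here we used $|v'-v|\ge s^2/2$ and $4>e$.

The division points of the $i$th curve form a convex polygon of $\tau$-length at most $W(A)+C\rho_i$. This polygon contains $A$, so its Euclidean length is at least $n/2$. For large $n$ we have $\rho_i\le11s\beta n$. If $\beta$ is small, each barrier therefore contributes at least
$$\exp\big(-W(A)-C\rho_i+n/(2s)\big)\ge\exp\big(-W(A)+n/(4s)\big).$$
Multiply over the $b+2$ barriers, recall that $W(A)=O(n)$, and sum over $A$ using (4). ∎

*Proof of Proposition 3.1.* Since $m(\omega)=O(n^2)$, the values of $\Pi(\omega)$ occupy $O(n^2)$ intervals of the form $[\Pi_0,2\Pi_0)$ with $\Pi_0$ a power of $2$. Keep only the patterns in the interval that contributes most to the sum in Lemma 6.4. By Lemma 6.3,
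$$\mathbb P\Big(\bigcup E_\omega\Big)\ge\sum\frac{\mathbb P(E_\omega)}{(7D)^{2m(\omega)}}\ge\Pi_0Z_j\exp\Big(\frac{\beta n^2}{4s}-o(n^2)\Big).$$
On the other hand, Lemma 6.2 and (3) give
$$\mathbb P(F_\omega)\le\Pi_0Z_j\exp\big(C_0n^2/J+o(n^2)\big)$$
for each of these patterns. Taking $J\ge8C_0s/\beta$, we obtain (c) with $\eta=\beta/(10s)$. ∎

## 7. The image of a barrier

It remains to prove Lemma 6.2. Assume the hypotheses of Proposition 3.1(b), fix paths witnessing $E_\omega$, and translate $Y$ so that $\phi(0)=0$.

For a vertex $z$ of $X$, let $B(z)$ be the ball of radius $r$ about $\phi(z)$ in the graph metric of $Y$. By our choice of $D$, if $d_X(S,z)\ge D/2$ then $\widehat S$ avoids $B(z)$. For large $s$, the balls belonging to the gate centres and to $z_*:=(D,0)$ are pairwise disjoint.

Let $A'$ be the component of $Y\setminus B(z_*)$ containing $\widehat A$. Every path from $A$ to a vertex outside $A\cup[0,z_*]$ passes through $z_*$. By Lemma 5.1, the set $A'$ is within distance $K$ of $\phi(A\cup[0,z_*])$, so it is finite.

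Moreover, $d_X=d_A$ on $A$. For $u,v\in A$ we therefore have
$$d_A(u,v)/K-K\le d_{A'}(\phi u,\phi v)\le2K\,d_A(u,v).$$
It follows that $A'$ is a translate of a core in $\mathcal C_{j+1}$.

For barrier $i$, let $I_i$ be the component of $Y\setminus\bigcup_kB(z_k)$ containing $\widehat{\mathcal R}_i^-$. Let $\mathrm{Out}_i$ be the set of vertices of $X$ that lie in its gates or outside its loop. Each gate is open, so its image is within distance $3KR$ of $\phi(z_k)$. Thus (G4) and Lemma 5.1 give
$$I_i\text{ contains no vertex within distance }2K\text{ of }\phi(\mathrm{Out}_i). \tag{5}$$
In particular, $I_i$ is finite.

**Claim 7.1.** *We have $A'\subset I_0$. For $0\le i\le b$ we have $I_i\cup\widehat{\mathcal R}_i^+\subset I_{i+1}$, and every path in $\mathbb Z^2$ from $I_i$ to infinity meets $\widehat{\mathcal R}_i^+$.*

*Proof.* A ball of barrier $i+1$ is connected and avoids the balls of barrier $i$. Its centre is not in $I_i$, by (5), so the ball avoids $I_i$. It also avoids $\widehat{\mathcal R}_i^+$, by (G1). Both of these connected sets are joined to $\widehat{\mathcal R}_{i+1}^-$ by the image of the part of the right ray between $\mathcal R_i^-$ and $\mathcal R_{i+1}^-$. This image avoids the balls of barrier $i+1$, so both sets lie in $I_{i+1}$. The same argument gives $A'\subset I_0$.

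For the last assertion we exhibit a $(D/2)$-shield. Take $S=\mathcal R_i^-$. Let $T$ consist of $\mathcal R_{i+1}^-$, the right ray beyond it, and the given infinite path. Let $L_3,L_7$ be the parts of the two rays between $\mathcal R_i^+$ and $\mathcal R_{i+1}^-$. Let $L_1,L_5$ be two spokes of barrier $i$, one midway along each of the two arcs between the rays. Finally, divide $\mathcal R_i^+$ into eight runs of consecutive $P_k^+$, with these four attachments in the middles of alternate runs. The required distances follow from (G1)–(G3).

By Lemma 5.2, the set $\widehat{\mathcal R}_i^+$ separates $\widehat S$ from $\widehat T$ in $\mathbb Z^2$. Now $\widehat T$ is infinite, connected and disjoint from $\widehat{\mathcal R}_i^+$. The set $I_i$ is connected, contains $\widehat S$, and avoids $\widehat{\mathcal R}_i^+$ by (5). The assertion follows. ∎

For $1\le i\le b$, the edges between $I_i$ and the infinite component of $\mathbb Z^2\setminus I_i$ are dual to a simple circuit $\Gamma_i$. None of these edges has an end in $I_{i-1}$, since otherwise some path from $I_{i-1}$ to infinity would avoid $\widehat{\mathcal R}_{i-1}^+\subset I_i$. Hence the circuits $\Gamma_i$ are edge-disjoint and cross no edge meeting $A'$.

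**Claim 7.2.** *For each $k$, the circuit $\Gamma_i$ contains a closed dual path from within distance $r+2$ of $\phi(z_k)$ to within distance $r+2$ of $\phi(z_{k+1})$. These paths can be chosen edge-disjoint.*

*Proof.* Every open edge crossed by $\Gamma_i$ leads from $I_i$ into some ball $B(z_k)$; give it the label $k$.

Let $U_k$ be the union of $B(z_k)$, $B(z_{k+1})$, $\widehat P_k^+$, and the images of the outer halves of $\sigma_k$ and $\sigma_{k+1}$. This set is connected, and it avoids $I_i$ by (5). The union of the $U_k$ is joined to infinity by the image of the right ray and the infinite path, again avoiding $I_i$. Hence every $U_k$ lies outside $\Gamma_i$.

The set $\widehat\sigma_k$ joins $I_i$ to $U_k$ and avoids all balls of barrier $i$ other than $B(z_k)$. So every label occurs.

The edges labelled $k$ or $k+1$ cut $\Gamma_i$ into arcs. At least two of these arcs, say $\alpha$ and $\alpha'$, have differently labelled ends. Suppose that each crosses a further open edge. These two edges can be joined outside $\Gamma_i$ through $\bigcup_{l\ne k-1,k,k+1}U_l$, while the ends of $\alpha$ can be joined outside $\Gamma_i$ through $U_k$. The two connections are disjoint by (G3), but their ends alternate around $\Gamma_i$. This is impossible in the plane.

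Thus one of the two arcs is closed. It runs between consecutive open edges labelled $k$ and $k+1$, so different values of $k$ give edge-disjoint arcs. ∎

*Proof of Lemma 6.2.* We now restore the barrier index, and put $y_{i,k}=\phi(z_{i,k})$. The pinched paths give $d_X(z_{i,k},z_{i,k+1})\le Cg_{i,k}$. They also show that every vertex of $\mathcal R_i^+$ is within $X$-distance $Cs$ of a gate centre. By Claim 7.1, the set $A'$ lies in the convex hull of $\widehat{\mathcal R}_i^+$. Finally, the core and the gates are within $X$-distance $O(n^2)$ of the origin.

The configuration of $Y$ therefore satisfies the following event, which we take as $F_\omega$. There exist a translate $A'\ni0$ of a core in $\mathcal C_{j+1}$ and lattice points $y_{i,k}$ for $1\le i\le b$, all within distance $n^3$ of the origin, such that:

1. the edges of $A'$ are open, and all but at most $C_K$ of the other edges meeting $A'$ are closed;
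2. $|y_{i,k+1}-y_{i,k}|\le C_Kg_{i,k}$, and for each $i$ the set $A'$ lies within distance $C_Ks$ of the convex hull of the points $y_{i,k}$;
3. there are edge-disjoint closed dual paths, crossing no edge that meets $A'$, which join the $(r+2)$-neighbourhoods of $y_{i,k}$ and $y_{i,k+1}$ for all $i$ and $k$.

Fix the core of which $A'$ is a translate, and write $\mu(A')$ for its weight. There are $n^{O(1)}$ choices for the translation and for the exceptional edges in item 1. Given these choices and the points, independence, the BK inequality and Theorem 2.1 bound the probability of items 1 and 3 by
$$C_K\,\mu(A')\prod_{i,k}C_K\,G(y_{i,k+1}-y_{i,k}).$$

We sum over the points of one barrier, which has $m\ge s$ gates, by a skeleton argument in the manner of [1]. Divide its cyclic sequence into $\lceil m/s\rceil$ blocks of at most $s$ steps. Fix the first point and the displacements $w_1,w_2,\dots$ of the blocks. Each displacement has length at most $C_Ks^2$. For large $s$ the number of choices is therefore at most
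$$n^7(C_Ks^2)^{2\lceil m/s\rceil}\le n^72^m.$$

By item 2, the set $A'$ is within distance $C_Ks^2$ of the convex hull of the endpoints of the blocks. Hence
$$\sum_l\tau(w_l)\ge W(A')-C_Ks^2.$$
For a block with displacement $w$, put $t=t_w$, or choose any $t_e$ if $w=0$. By (2), the sum over its increments $x_k$ satisfies
$$\sum_{\substack{\sum x_k=w\\|x_k|\le C_Kg_{i,k}}}\prod_kG(x_k)\le e^{-\tau(w)}\prod_k\ \sum_{|x|\le C_Kg_{i,k}}G(x)e^{\langle t,x\rangle}\le e^{-\tau(w)}\prod_kC_Kg_{i,k}.$$
Each barrier thus contributes at most
$$n^{O(1)}e^{-W(A')}\prod_k\lambda g_{i,k},$$
where $\lambda\ge1$ depends only on $p$ and $K$. Multiplying over $1\le i\le b$ and summing over the cores in $\mathcal C_{j+1}$, we obtain
$$\mathbb P(F_\omega)\le n^{O(n)}Z_{j+1}\,\Pi(\omega).$$
This proves Lemma 6.2, and completes the proof of Theorem 1.3. ∎
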